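\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage[alphabetic,lite]{amsrefs}

\newcommand{\defi}[1]{{\bf\upshape\sffamily #1}}
\def\kk{{\mathbf k}}
\def\lra{\longrightarrow}
\newcommand{\oo}{\otimes}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\ch}[1]{\langle #1\rangle}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\RInd}{\operatorname{RInd}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Kh}{\operatorname{Kh}}
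\newcommand{\CKh}{\operatorname{CKh}}
\newcommand{\Kos}{\operatorname{Kos}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Khovanov homology and line bundles]{Khovanov homology and the cohomology of line bundles on flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that in positive characteristic, the cohomology of line bundles on flag varieties computes the Khovanov homology of all knots. To a grid diagram of even size $m$ and a prime $p\geq 2m$ we attach an explicit line bundle on the variety of complete flags in $4p$-dimensional space. Its cohomology in characteristic $p$ is the reduced Khovanov homology of the knot, tensored with an exterior algebra on $m$ generators. The unreduced Khovanov homology of any link is obtained in a similar way from a homogeneous vector bundle. Conversely, for $p\geq 2n$ we compute the composition factors of the cohomology of every line bundle on the flag variety of $\GL_n$ whose $\rho$-shifted weight has width less than $2p$, which is the first range where Bott's theorem fails. The multiplicities are given by the sutured Khovanov homology of explicit tangles.
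\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The purpose of this paper is to relate the cohomology of line bundles on the \defi{complete flag variety} $\Fl_n$, over a field of characteristic $p>0$, to the homology theory for links introduced by Khovanov \cite{kho}. Assuming only a linear lower bound on $p$, we show that:
\begin{itemize}
 \item the reduced Khovanov homology of any knot is, up to an exterior algebra factor, the cohomology of an explicit line bundle,
 \item the Khovanov homology of any link is computed by the cohomology of an explicit homogeneous vector bundle, and
 \item in the first range of weights where Bott's theorem fails, the cohomology of every line bundle is computed by Khovanov complexes of explicit tangles.
\end{itemize}
In characteristic zero a line bundle on $\Fl_n$ has at most one non-zero cohomology group, which is irreducible. Finding a replacement for this statement in characteristic $p$ has been an open problem since the 1970s (see \cite{andersen-survey} for a survey). The general results include Kempf's vanishing theorem, the strong linkage principle \cite{andersen-linkage}, and a criterion for the non-vanishing of $H^1$ \cite{andersen-h1}. The case $n=3$ is treated in \cites{griffith,donkin,liu}. For the incidence correspondence, the vanishing behavior was found by Gao and Raicu \cite{gao-raicu}, and the characters by Kyomuhangi, Marangone, Raicu and Reed \cites{KMRR,KMRR2}. In these examples the cohomology lives in at most two degrees, while line bundles with cohomology in many degrees appear in the stable theory of \cite{rai-vdb}. Our results show that a solution of the general problem must include a computation of the Khovanov homology of all knots. This is so even when $p$ is large compared to $n$, the weight has width less than $4p$, and the linkage principle allows only one composition factor.

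We work over an algebraically closed field $\kk$ of odd characteristic $p$, and we label line bundles by their $\rho$-shifted weights. For $\ul{l}=(l_1,\cdots,l_n)\in\bb{Z}^n$ we set $\lambda_i=l_i+i-1$ and write
\[ H^i(\ul{l}) = H^i(\Fl_n,\mc{O}(\lambda)),\]
with the convention that $H^0(\ul{l})\neq 0$ if and only if $\ul{l}$ is strictly decreasing. In that case $\nabla(\ul{l})=H^0(\ul{l})$, $\Delta(\ul{l})$ and $L(\ul{l})$ denote the induced, Weyl and simple $\GL_n$-modules of highest weight $\lambda$. The \defi{width} of $\ul{l}$ is $\max(l_i)-\min(l_i)$, and we put
\[\inv(\ul{l})=\#\{i<j : l_i<l_j\}.\]
Bott's theorem remains true when the width is at most $p$ \cite{jantzen}*{II.5.5}: the cohomology vanishes if $\ul{l}$ has a repeated entry, and otherwise it is a simple module in degree $\inv(\ul{l})$.

\medskip

\noindent{\bf Line bundles from grid diagrams.} A \defi{grid diagram} $\Gamma$ of size $m$ is a list of pairs $0\leq a_i<b_i\leq m-1$, $i=1,\cdots,m$, in which each of $0,\cdots,m-1$ occurs exactly twice. We draw the horizontal segments $[a_i,b_i]\times\{i\}$ in the plane, and join endpoints with the same abscissa by vertical segments, which pass over the horizontal ones. Every link has grid diagrams of all sufficiently large sizes \cite{cromwell}. Once the link is oriented, the $i$-th horizontal segment runs from $u_i$ to $v_i$, where $\{u_i,v_i\}=\{a_i,b_i\}$.

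Suppose that $\Gamma$ represents a knot $K$ and that $m$ is even. Traveling along $K$, we give the horizontal segments the signs $+$ and $-$ alternately. We define $\ul{l}(\Gamma),\ul{l}^{\sharp}(\Gamma)\in\bb{Z}^{4m}$ by concatenating, for $i=1,\cdots,m$, the quadruples
\[
\begin{array}{c|c|c}
\text{sign} & \ul{l}(\Gamma) & \ul{l}^{\sharp}(\Gamma)\\ \hline
+ & (b_i+2p,\ a_i+p,\ a_i,\ b_i+2p) & (b_i+2p,\ v_i+p,\ u_i,\ a_i+2p)\\
- & (a_i-p,\ b_i+p,\ b_i,\ a_i-p) & (b_i-p,\ v_i+p,\ u_i,\ a_i-p)
\end{array}
\]
The second sequence only serves to record a shift in degree. We let $\ul{f}$ be the concatenation of the quadruples $(c+2p,c+p,c,c-p)$ for $c=m,\cdots,p-1$. Finally, we write
\[ P_K(t) = \sum_i \dim\widetilde{\Kh}{}^i(K;\kk)\cdot t^i\]
for the Poincar\'e polynomial of \defi{reduced Khovanov homology} with respect to the homological grading. It is $1$ for the unknot and $1+t^2+t^3$ for the right-handed trefoil. Our main result is as follows.

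\begin{theorem}\label{thm:main}
Let $\Gamma$ be a grid diagram of even size $m$ for a knot $K$, and let $p\geq 2m$.
\begin{enumerate}
\item On $\Fl_{4m}$ we have $H^i(\ul{l}(\Gamma))\simeq L^{\oplus d_i}$, where $L$ is the simple $\SL_{4m}$-module of highest weight $(p-m)(\omega_m+\omega_{2m}+\omega_{3m})$, and
\[ \sum_i d_i\cdot t^i = t^{s}\cdot(1+t)^m\cdot P_K(t),\qquad s=\inv(\ul{l}^{\sharp}(\Gamma)).\]
\item On $\Fl_{4p}$, the group $\SL_{4p}$ acts trivially on $H^i(\ul{l}(\Gamma),\ul{f})$, and
\[ \sum_i \dim H^i(\ul{l}(\Gamma),\ul{f})\cdot t^i = t^{s'}\cdot(1+t)^m\cdot P_K(t),\qquad s'=\inv(\ul{l}^{\sharp}(\Gamma),\ul{f}).\]
\end{enumerate}
\end{theorem}

\begin{example}\label{ex:trefoil}
The pairs $(0,2),(1,3),(2,4),(0,3),(1,5),(4,5)$ form a grid diagram for the left-handed trefoil, and we may take the signs $+,+,-,-,-,+$. We get
\[
\begin{aligned}
\ul{l}(\Gamma)=(&2p+2,p,0,2p+2,\ \ 2p+3,p+1,1,2p+3,\ \ 2-p,p+4,4,2-p,\\
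&{-p},p+3,3,-p,\ \ 1-p,p+5,5,1-p,\ \ 2p+5,p+4,4,2p+5),
\end{aligned}
\]
$s=127$, and $P_K(t)=1+t^{-2}+t^{-3}$. In characteristic zero this line bundle on $\Fl_{24}$ has no cohomology. In characteristic $p\geq 13$ it has cohomology precisely in degrees $124,\cdots,133$, where the multiplicities of $L$ are
\[ 1,\ 7,\ 21,\ 36,\ 41,\ 36,\ 27,\ 16,\ 6,\ 1.\]
\end{example}

Theorems about knots now become theorems about line bundles. Reduced Khovanov homology has dimension one only for the unknot \cite{KM}, and for alternating knots it is supported on a single diagonal \cites{lee,MO}. This gives the following.

\begin{corollary}\label{cor:knots}
Consider the line bundle on $\Fl_{4p}$ from Theorem~\ref{thm:main}(2).
\begin{enumerate}
\item Its total cohomology has dimension $2^m$ if and only if $K$ is the unknot.
\item If $K$ is alternating, with Jones polynomial $V_K(t)$, then the dimensions of its cohomology groups are, up to a shift in degree, the absolute values of the coefficients of $(1-t)^m\cdot V_K(t)$.
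\end{enumerate}
\end{corollary}

\medskip

\noindent{\bf Vector bundles and unreduced homology.} For $0\leq a<b<p$ we let $T(a,b)$ be the indecomposable tilting $\GL_2$-module with the same highest weight as $\nabla(b+p,a)$. A grid diagram $\Gamma$ determines a homogeneous vector bundle $\mc{T}_{\Gamma}$ on the partial flag variety $\Fl(2,4,\cdots,2m-2;2m)$, associated with the representation
\[ T(a_1,b_1)\boxtimes\left(T(a_2,b_2)\oo{\det}^{2}\right)\boxtimes\cdots\boxtimes\left(T(a_m,b_m)\oo{\det}^{2m-2}\right)\]
of the Levi subgroup $\GL_2^m$. We write $L_0=L(p+m-1,\cdots,p,m-1,\cdots,0)$.

\begin{theorem}\label{thm:vector-bundle}
If $\Gamma$ is a grid diagram of size $m$ for an oriented link $K$, and $p\geq 2m$, then
\[ H^i(\mc{T}_{\Gamma})\simeq L_0\oo\Kh^{i-s_0}(K;\kk),\qquad s_0=\inv(v_1+p,u_1,\cdots,v_m+p,u_m).\]
\end{theorem}

To pass from Theorem~\ref{thm:vector-bundle} to line bundles, we show that each quadruple in $\ul{l}(\Gamma)$ behaves like the cone of the nilpotent endomorphism of $T(a_i,b_i)$ (Proposition~\ref{prop:quadruple}). These $m$ cones are responsible for the factor $(1+t)^m$. The quadruples have no cohomology in characteristic zero, and their non-vanishing in characteristic $p$ comes from the exceptional cohomology on the $3$-dimensional incidence correspondence.

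\medskip

\noindent{\bf The first range beyond Bott's theorem.} We next consider an arbitrary $\ul{l}\in\bb{Z}^n$ of width less than $2p$. After a twist by the determinant we may assume that $0\leq l_i<2p$. We label an integer in this range by $\uparrow$ if it is at least $p$, and by $\downarrow$ otherwise, and we take residues modulo $p$ in $\{0,\cdots,p-1\}$. By linkage, $L(\ul{\mu})$ can occur in $H^i(\ul{l})$ only if $\ul{\mu}$ has entries in $[0,2p)$, and has the same sum and the same multiset of residues as $\ul{l}$. For such a $\ul{\mu}$ we draw a tangle $D(\ul{l},\ul{\mu})$ in two steps.
\begin{itemize}
\item We draw a braid with strands $1,\cdots,n$, any two of which cross at most once, with the smaller index passing over. At the bottom, strand $i$ carries the label of $l_i$. There the strands labeled $\uparrow$ are to the left of those labeled $\downarrow$, and in each group the indices decrease from left to right. At the top, the residues of the $l_i$ weakly increase from left to right.
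\item We write the labels of the entries of $\ul{\mu}$ at the top, in increasing order of residues, with $\uparrow$ before $\downarrow$ in case of a tie. We read $\uparrow$ and $\downarrow$ as opening and closing parentheses, and join matching pairs by caps. The remaining points stay as labeled endpoints.
\end{itemize}
A complete resolution of $D(\ul{l},\ul{\mu})$ is \defi{admissible} if its arcs can be oriented so as to agree with the arrows at their endpoints. With $A=\kk[y]/(y^2)$, we attach $A^{\oo c}$ to an admissible resolution with $c$ circles, and $0$ to all other resolutions. The edge maps are those of Khovanov, where merging a circle into an arc is $1\mapsto 1$, $y\mapsto 0$, and splitting a circle off an arc is $1\mapsto y$. We write $\CKh(\ul{l},\ul{\mu})$ for the resulting complex, normalized so that the resolution in which all crossings are smoothed horizontally lies in degree $0$. Up to a shift, this is the \defi{sutured Khovanov complex} of the tangle \cites{GW,GN}.

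\begin{theorem}\label{thm:width-2p}
If $p\geq 2n$ and $\ul{l},\ul{\mu}$ are as above, then for all $i$ we have
\[ \left[H^i(\ul{l}):L(\ul{\mu})\right] = \dim H^{i-\nu}\left(\CKh(\ul{l},\ul{\mu})\right),\qquad \nu=\#\{j<k : l_j<p\leq l_k\}.\]
\end{theorem}

For decreasing $\ul{l}$ the theorem gives the decomposition numbers in this range, so it also determines the characters of all the groups $H^i(\ul{l})$.

\begin{example}\label{ex:SL3}
Let $\ul{l}=(p+1,0,p+1)$ and $\ul{\mu}=(p+1,p,1)$, so that $\nu=1$. The strands are ordered $3,1,2$ at the bottom. We order them $2,3,1$ at the top, where the last two are joined by a cap. Three of the four resolutions are admissible, and $\CKh(\ul{l},\ul{\mu})$ is the complex $\kk^2\to A$ in degrees $0,1$, with image $\kk\cdot y$. We recover the familiar fact that $H^1(\ul{l})\simeq H^2(\ul{l})\simeq L(\ul{\mu})$.
\end{example}

\medskip

\noindent{\bf Relation to other constructions of link homology.} The idea that translation functors act as cups and caps goes back to Bernstein--Frenkel--Khovanov \cite{BFK}. It was developed for parabolic category $\mc{O}$ by Stroppel \cite{stroppel} and Brundan--Stroppel \cite{BS}, and our cap diagrams are theirs. The form of this idea that we use (Theorem~\ref{thm:known}) is assembled from \cites{CR,rouquier,LQR,BHPW}. Cautis and Kamnitzer \cite{CK} obtain Khovanov homology from Fourier--Mukai functors between varieties over $\bb{C}$, and Galashin and Lam \cite{GL} relate extensions of Verma modules to the triply graded homology of Richardson links. The new point here is that an arbitrary knot is encoded in the weight of a single line bundle. We do not recover the quantum grading, and we do not know whether the lower bounds on $p$ can be avoided by choosing other weights.

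\medskip

\noindent{\bf Organization.} Section~\ref{sec:prelim} sets up derived parabolic induction and its interaction with weight spaces and translation functors. In Section~\ref{sec:crossings} we show that exchanging two consecutive residues has the effect of a crossing. We apply this to grid diagrams in Section~\ref{sec:vector-bundles}, proving Theorem~\ref{thm:vector-bundle}. Section~\ref{sec:line-bundles} contains a calculation on $\Fl_4$ and the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:width-2p} is devoted to Theorem~\ref{thm:width-2p}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The induction product.} We let $\mc{D}_n$ be the bounded derived category of finite dimensional rational $\GL_n$-modules, with $X[1]^i=X^{i+1}$. For $n=n_1+n_2$ we let $P\subset\GL_n$ be the block lower triangular parabolic subgroup with Levi factor $\GL_{n_1}\times\GL_{n_2}$, and for $X\in\mc{D}_{n_1}$, $Y\in\mc{D}_{n_2}$ we define
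\[ X\circ Y = \RInd_P^{\GL_n}\left(X\boxtimes(Y\oo{\det}^{n_1})\right)\in\mc{D}_n.\]
This product is triangulated in each variable, and it is associative by the transitivity of induction. If $\ch{a}$ denotes the character of $\GL_1$ of weight $a$, then
\[ \bH(\ul{l}) := \ch{l_1}\circ\cdots\circ\ch{l_n}\]
has cohomology groups $H^i(\ul{l})$. By Kempf's theorem, $\bH(\ul{l})=\nabla(\ul{l})$ when $\ul{l}$ is strictly decreasing. The cohomology of the projective line gives
\begin{equation}\label{eq:bott}
\ch{a}\circ\ch{a}=0,\qquad \ch{a}\circ\ch{b}\simeq\ch{b}\circ\ch{a}[-1]\quad\text{ for }0<b-a\leq p.
\end{equation}

By the composition factors of $X\in\mc{D}_n$ we mean those of its cohomology. The \defi{entries} of $X$ are the integers that appear in some $\ul{\mu}$ such that $L(\ul{\mu})$ is a composition factor of $X$. The \defi{content} of $\ul{\mu}$ is the vector $\kappa=(\kappa_r)$, where $\kappa_r$ counts the entries of $\ul{\mu}$ with residue $r$, and we say that $X$ has content $\kappa$ if all its composition factors do. The strong linkage principle \cite{jantzen}*{II.6.13, II.6.17} shows that $\mc{D}_n$ is the direct sum of its subcategories of fixed content. It also has the following consequence, to which we refer as \defi{linkage}:
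\begin{quote}
if $L(\ul{\mu})$ is a composition factor of $\bH(\ul{l})$, then $\ul{\mu}$ has the same content and the same sum as $\ul{l}$, and $\min(l_i)\leq\mu_j\leq\max(l_i)$ for all $j$.
\end{quote}
The objects of a given content with entries in an interval $I$ are generated, as a triangulated category, by the modules $\nabla(\ul{\mu})$ among them. Therefore contents add under $\circ$, and if $X,Y$ have entries in $I$ then so does $X\circ Y$. If all composition factors of $X$ are isomorphic to a module $L=L(\ul{\mu})=\nabla(\ul{\mu})$, then $X$ is a direct sum of shifts of $L$, because $\Ext^{>0}(\Delta(\ul{\mu}),\nabla(\ul{\mu}))=0$.

We will use two symmetries. The first is the contravariant duality $X\mapsto X^{\dagger}$, which fixes the simple modules and exchanges $\Delta(\ul{\mu})$ with $\nabla(\ul{\mu})$. The parabolic opposite to $P$ is conjugate to the one with blocks $(n_2,n_1)$, so Serre duality on $\GL_n/P$ gives
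\begin{equation}\label{eq:serre}
(X\circ Y)^{\dagger}\simeq Y^{\dagger}\circ X^{\dagger}[n_1n_2].
\end{equation}
The second is the exact involution $\iota$ obtained by twisting with the automorphism $g\mapsto w_0(g^t)^{-1}w_0^{-1}$, where $w_0$ is the longest permutation, and tensoring with ${\det}^{2p+n-2}$. It satisfies
\begin{equation}\label{eq:iota}
\iota\ch{a}=\ch{2p-1-a},\qquad \iota(X\circ Y)\simeq\iota Y\circ\iota X.
\end{equation}

\subsection{Removing an extreme entry.} For a $\GL_n$-module $M$ we let $M_w$ be the sum of the weight spaces whose first coordinate is $w$, and we consider the $\GL_{n-1}$-module $\tau_wM=M_w\oo{\det}^{-1}$. The functor $\tau_w$ is exact. If $\mu_1<w$ then it kills $L(\ul{\mu})$, and if $\mu_1=w$ then (see \cite{jantzen}*{II.2.11, II.5.21})
\begin{equation}\label{eq:smith}
\tau_wL(\ul{\mu})=L(\mu_2,\cdots,\mu_n),\qquad \tau_w\nabla(\ul{\mu})=\nabla(\mu_2,\cdots,\mu_n).
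\end{equation}

\begin{lemma}\label{lem:removal}
Suppose that $X\in\mc{D}_{n_1}$ and $Y\in\mc{D}_{n_2}$ have entries at most $w$.
\begin{enumerate}
\item If $w$ is not an entry of $Y$ then $\tau_w(X\circ Y)\simeq(\tau_wX)\circ Y$.
\item If $w$ is not an entry of $X$ then $\tau_w(X\circ Y)\simeq X\circ(\tau_wY)[-n_1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Z$ has entries less than $w$, then evaluation at the identity gives a natural map $\tau_w(\ch{w}\circ Z)\to Z$. It is an isomorphism for $Z=\nabla(\ul{\mu})$ by Kempf's theorem and \cite{jantzen}*{II.5.21}, and hence for all such $Z$.

Choose a complex representing $X$. The sum $X_{<w}$ of the $X_j$ with $j<w$ is stable under the parabolic with blocks $(1,n_1-1)$, and the inclusion $X_w\subset X/X_{<w}$ is a quasi-isomorphism. By Frobenius reciprocity we get a morphism $X\to\ch{w}\circ\tau_wX$. It becomes an isomorphism after applying $\tau_w$, so its cone $X'$ has entries less than $w$. In case (1) the same is true of $X'\circ Y$, and therefore
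\[\tau_w(X\circ Y)\simeq\tau_w(\ch{w}\circ\tau_wX\circ Y)\simeq\tau_wX\circ Y.\]
Since $\tau_w$ commutes with $\dagger$, part (2) follows from (1) and \eqref{eq:serre}, the shift being $n_1(n_2-1)-n_1n_2=-n_1$.
\end{proof}

The functor $\sigma_w=\iota\,\tau_{2p-1-w}\,\iota$ removes a smallest entry $w$ in the same way. By \eqref{eq:iota}, if $X,Y$ have entries at least $w$ then
\begin{equation}\label{eq:sigma}
\sigma_w(X\circ Y)\simeq\begin{cases} X\circ(\sigma_wY) & \text{if $w$ is not an entry of $X$},\\ (\sigma_wX)\circ Y[-n_2] & \text{if $w$ is not an entry of $Y$}.\end{cases}
\end{equation}
Removing the entries one at a time, in decreasing order, we recover a classical fact.

\begin{corollary}\label{cor:top-factor}
If $\ul{l}$ has distinct entries and $\ul{\mu}$ is its decreasing rearrangement, then $L(\ul{\mu})$ occurs exactly once in $\bH(\ul{l})$, in degree $\inv(\ul{l})$.
\end{corollary}

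\subsection{Translation functors.}\label{subsec:translation} Let $V=\kk^n$ and $0\leq r\leq p-2$. For $X$ of content $\kappa$, we let $F_rX$ be the component of $V\oo X$ whose content is obtained from $\kappa$ by changing one residue $r$ into $r+1$. Similarly, $E_rX$ is the component of $V^{\vee}\oo X$ in which one residue $r+1$ is changed into $r$. These functors are exact and biadjoint, and we have $F_rX=0$ if $\kappa_r=0$, and $E_rX=0$ if $\kappa_{r+1}=0$. They restrict to mutually inverse equivalences between contents with $(\kappa_r,\kappa_{r+1})=(1,0)$ and $(0,1)$ \cite{jantzen}*{II.7.9}.

As a $P$-module, $V$ is an extension $0\to V_2\to V\to V_1\to 0$, where $V_i=\kk^{n_i}$. The tensor identity then gives natural exact triangles
\begin{equation}\label{eq:leibniz}
\begin{gathered}
X\circ F_rY\lra F_r(X\circ Y)\lra F_rX\circ Y\overset{+1}{\lra},\\
E_rX\circ Y\lra E_r(X\circ Y)\lra X\circ E_rY\overset{+1}{\lra}.
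\end{gathered}
\end{equation}
From now on, each factor in a product $X_1\circ\cdots\circ X_k$ is assumed to have a fixed content. By \eqref{eq:leibniz}, if the residue $r$ occurs in only one factor, then $F_r$ acts on the product by acting on that factor. The same holds for $E_r$ and the residue $r+1$. We need one more rule of this kind.

\begin{lemma}\label{lem:double}
Suppose that the residue $r$ does not occur in $X=X_1\circ\cdots\circ X_k$, and that $r+1$ occurs exactly twice, in factors $X_i,X_j$ with $i\neq j$. If $X'$ is obtained by applying $E_r$ to both $X_i$ and $X_j$, then $E_r^2X\simeq X'\oplus X'$.
\end{lemma}

\begin{proof}
The object $E_r^2X$ is the component of $V^{\vee}\oo V^{\vee}\oo X$ with the content of $X'$, and $V^{\vee}\oo V^{\vee}=\Sym^2V^{\vee}\oplus\bigwedge^2V^{\vee}$ since $p$ is odd. As a module over the parabolic subgroup, each summand has a filtration in which $V_i^{\vee}\oo V_j^{\vee}$ appears once. This subquotient contributes $X'$, and the others contribute nothing in the given content.
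\end{proof}

\subsection{Some $\GL_2$-modules.} For $0\leq a<b<p$ we consider the Steinberg module $S(a)=\ch{a+p}\circ\ch{a}$ and the tilting module
\[ T(a,b)=F_{b-1}\cdots F_{a+1}F_aS(a).\]
The latter is uniserial with composition factors $L_-,L_+,L_-$, where $L_-=L(a+p,b)$ and $L_+=L(b+p,a)$ \cite{jantzen}*{II.E.1}. Thus $\End T(a,b)=\kk[x]/(x^2)$, where $x$ has image $L_-$. We define
\[ C(a,b)=\left[T(a,b)\overset{x}{\lra}T(a,b)\right],\quad\text{ placed in degrees }0,1.\]
If $E_r$ or $F_r$ changes the content $\{a,b\}$ into $\{a',b'\}$ with $a'<b'$, then it is an equivalence. It therefore takes $T(a,b)$ to $T(a',b')$, and $C(a,b)$ to $C(a',b')$.

\section{Translation functors and crossings}\label{sec:crossings}

In this section we explain how tangles enter. For a content with $\kappa_r=\kappa_{r+1}=1$, the unit and the counit of the two adjunctions between $E_r$ and $F_r$ define complexes of exact functors
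\[ \Theta_r^+=\left[\Id\lra F_rE_r\right],\qquad\Theta_r^-=\left[F_rE_r\lra\Id\right],\]
where $F_rE_r$ lies in degree $0$. They act on complexes by totalization, and each is adjoint to the other on both sides. When all the factors are characters, the next result is the classical wall-crossing exact sequence for line bundle cohomology \cite{jantzen}*{Chapter~II.7}. We will need it for arbitrary factors.

\begin{proposition}\label{prop:crossing}
Suppose that the residues $r$ and $r+1$ occur exactly once in $X=X_1\circ\cdots\circ X_k$, in the factors $X_i$ and $X_j$ respectively, where $i\neq j$. Let $X'$ be obtained from $X$ by replacing $X_i$ with $F_rX_i$, and $X_j$ with $E_rX_j$. Then
\[ X'\simeq\Theta_r^+X\quad\text{ if }i<j,\qquad X'\simeq\Theta_r^-X\quad\text{ if }i>j.\]
\end{proposition}

\begin{proof}
By associativity and \eqref{eq:leibniz} we may assume that $k=2$. We write $M=X_1\boxtimes X_2$, viewed as a complex of $P$-modules, and we suppress the twist by the determinant.

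Suppose first that $i=1$, $j=2$. We let $N=X_1\boxtimes E_rX_2$, $Z=X_1\circ E_rX_2$, and consider the projection
\[ \pi:V^{\vee}\oo M\lra V_2^{\vee}\oo M\lra N.\]
Its adjoint is the composition $\pi':M\to V_2\oo N\subset V\oo N$. Here the first arrow is given by the unit $X_2\to F_rE_rX_2$, which is an isomorphism because $E_r$ is an equivalence on the content of $X_2$. The tensor identity is compatible with the evaluation and coevaluation maps of $V$. Therefore, after inducing and projecting to the relevant contents, $\pi$ and $\pi'$ yield adjoint morphisms
\[ E_rX\lra Z\qquad\text{and}\qquad X\lra F_rZ.\]
The first is an isomorphism by \eqref{eq:leibniz}, since $E_rX_1=0$, so it identifies the second with the unit $X\to F_rE_rX$. By the description of $\pi'$, the second morphism is also the first arrow in the triangle
\[ X_1\circ F_rE_rX_2\lra F_rZ\lra F_rX_1\circ E_rX_2\overset{+1}{\lra}.\]
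It follows that $X'$ is the cone of the unit, which is $\Theta_r^+X$.

If $i=2$, $j=1$, we let $N=E_rX_1\boxtimes X_2$ and start from the inclusion $N\to V_1^{\vee}\oo M\subset V^{\vee}\oo M$, which induces an isomorphism $E_rX_1\circ X_2\simeq E_rX$. Its adjoint $V\oo N\to V_1\oo N\to M$ is given by the counit $F_rE_rX_1\simeq X_1$. As above, the counit $F_rE_rX\to X$ is then identified with the second arrow in the triangle
\[ X'\lra F_r(E_rX_1\circ X_2)\lra F_rE_rX_1\circ X_2\overset{+1}{\lra},\]
so that $X'\simeq\Theta_r^-X$.
\end{proof}

We now fix $m$ with $2m\leq p$, and let $\mc{C}$ be the category of $\GL_{2m}$-modules whose entries lie in $[0,2p)$ and have residues less than $2m$. It is the direct sum of the subcategories $\mc{C}_{\kappa}$ of content $\kappa$, where $\kappa\in\{0,1,2\}^{2m}$ has sum $2m$, and it is preserved by $E_r,F_r$ for $0\leq r\leq 2m-2$. If $\kappa\in\{0,2\}^{2m}$ then $\mc{C}_{\kappa}$ is semisimple with a unique simple object, which is $L_0$ when $\kappa=(2^m,0^m)$. We let $\mc{A}=\bigoplus\mc{A}_{\kappa}$ be the smallest full additive subcategory of $\mc{C}$ that contains $L_0$ and is closed under these functors and under direct summands.

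On the topological side, we let $\mc{B}_{\kappa}$ be Bar-Natan's additive category of dotted cobordisms over $\kk$ \cite{bar-natan}*{Section~11.2}, with the grading forgotten. Its objects are sums of flat tangles lying below a line, with endpoints $\{r:\kappa_r=1\}$. A closed circle is isomorphic to $A\oo\emptyset$. The indecomposable objects are the crossingless matchings, and their endomorphism rings are tensor powers of $A$, generated by the dots on the arcs. We define functors $E_r,F_r$ between the categories $\mc{B}_{\kappa}$ by stacking a flat tangle on top. This tangle is a cup if $(\kappa_r,\kappa_{r+1})$ becomes $(1,1)$, it is a cap if $(\kappa_r,\kappa_{r+1})$ was $(1,1)$, and in the remaining cases it moves one endpoint between $r$ and $r+1$. The following is a combination of known results.

\begin{theorem}\label{thm:known}
There are $\kk$-linear equivalences $\mc{A}_{\kappa}\simeq\mc{B}_{\kappa}$ that commute with all $E_r,F_r$ up to natural isomorphism.
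\end{theorem}

\begin{proof}
The functors $E_r,F_r$ make $\mc{C}$ into an integrable $2$-representation of $\mathfrak{sl}_{2m}$ on which the dots act nilpotently, by \cite{CR}*{Section~7.5} and \cite{rouquier}*{Section~5.3} (see also \cite{BSW}). By \cite{LQR}*{Section~3}, the same is true for the categories of $\mathfrak{gl}_2$-webs from $(2^m,0^m)$ to $\kappa$ and foams between them, where $E_r,F_r$ act by adding a rung to a ladder. By the main theorem of \cite{BHPW}, erasing the $2$-labeled edges extends to an equivalence with Bar-Natan's categories, compatible with stacking. So $\bigoplus\mc{B}_{\kappa}$ is also such a $2$-representation, and it is generated by the empty diagram in $\mc{B}_{(2^m,0^m)}$. The choice of scalars in the quiver Hecke relations plays no role, since the Dynkin diagram is a tree.

We now apply Rouquier's uniqueness theorem \cite{rouquier}*{Section~5.1.2}, \cite{BD}*{Section~4}. It states that in an idempotent complete $2$-representation of this kind, an object of weight $\Lambda$ that is killed by all $E_r$ and has endomorphism ring $\kk$ generates a copy of the minimal categorification of highest weight $\Lambda$. Both $L_0$ and the empty diagram satisfy the hypotheses, with the same $\Lambda$.
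\end{proof}

Two adjunctions between the same pair of functors differ by an automorphism of one of the functors, so the isomorphism classes of the complexes $\Theta_r^{\pm}$ do not depend on the adjunctions. In $\mc{B}_{(1^{2m})}$ we may take the unit and counit to be saddle cobordisms. Hence, under Theorem~\ref{thm:known}, $\Theta_r^+$ is given by stacking Bar-Natan's complex for a crossing of the strands $r,r+1$ whose overstrand ascends to the right. Likewise $\Theta_r^-$ corresponds to the crossing whose overstrand ascends to the left. In both cases the horizontal smoothing lies in degree $0$. Proposition~\ref{prop:crossing} can thus be summarized as follows: \emph{when two residues are exchanged, the one belonging to the earlier factor passes over.} For a braid diagram $\beta$ we write $\Theta_{\beta}$ for the corresponding composition of the complexes $\Theta_r^{\pm}$.

\section{Tilting bundles and Khovanov homology}\label{sec:vector-bundles}

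Throughout this section $\Gamma$ is a grid diagram of size $m\leq p/2$ for an oriented link $K$, and $s_0$ is as in Theorem~\ref{thm:vector-bundle}. We write $\CKh(D)$ for the Khovanov complex over $\kk$ of a link diagram $D$. A marked point on $D$ gives an endomorphism of $\CKh(D)$, namely multiplication by $y$ on the circle through that point. For $m$ marked points we get commuting endomorphisms $y_1,\cdots,y_m$, and we write $\Kos(y_1,\cdots,y_m;-)$ for the associated Koszul complex, with Koszul degrees $0,\cdots,m$. Applied to $\CKh(D)$, this gives the \defi{pointed Khovanov complex} of Baldwin--Levine--Sarkar \cite{BLS}. The first isomorphism below is Theorem~\ref{thm:vector-bundle}.

\begin{proposition}\label{prop:grid}
There is a diagram $D$ of $K$ with $m$ marked points such that
\[
\begin{aligned}
T(a_1,b_1)\circ\cdots\circ T(a_m,b_m)&\simeq L_0\oo\CKh(D)[-s_0],\\
C(a_1,b_1)\circ\cdots\circ C(a_m,b_m)&\simeq L_0\oo\Kos(y_1,\cdots,y_m;\CKh(D))[-s_0].
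\end{aligned}
\]
\end{proposition}

\begin{proof}
We build $D$ from the bottom up, as the plat closure of a braid. We set $e=3\binom{m}{2}$.

{\bf Step 1: cups.} Let $S_i=S(2i-2)$, $T_i=T(2i-2,2i-1)$ and $C_i=C(2i-2,2i-1)$, and let $L_0'$ be the simple object of $\mc{C}_{(2,0,\cdots,2,0)}$. By Corollary~\ref{cor:top-factor} we have $S_1\circ\cdots\circ S_m\simeq L_0'[-e]$, and so \eqref{eq:leibniz} gives
\[ T_1\circ\cdots\circ T_m\simeq U[-e],\quad\text{ where }U=F_0F_2\cdots F_{2m-2}L_0'.\]
Under Theorem~\ref{thm:known}, $L_0'$ corresponds to the empty diagram and $U$ to $m$ cups placed side by side. In particular $\End(U)=\kk[y_1,\cdots,y_m]/(y_1^2,\cdots,y_m^2)$, where $y_i$ is a dot on the $i$-th cup.

The nilpotent endomorphisms $x_i$ of the modules $T_i$ induce an algebra homomorphism
\begin{equation}\label{eq:x-to-y}
\kk[x_1,\cdots,x_m]/(x_1^2,\cdots,x_m^2)\lra\End(U),
\end{equation}
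and we claim that it is bijective. We have $E_{2i-2}T_i\simeq S_i\oo\kk^2$. The endomorphism $x_i$ acts on $\kk^2$ by a non-zero operator, since $E_{2i-2}$ sends its image $\nabla(2i-2+p,2i-1)$ to $S_i$. By the naturality of \eqref{eq:leibniz}, the product $x_1\cdots x_m$ acts non-trivially on
\[ E_0E_2\cdots E_{2m-2}U\simeq L_0'\oo(\kk^2)^{\oo m}.\]
So \eqref{eq:x-to-y} is injective on the socle, hence injective, and the claim follows by comparing dimensions.

Each term of the complex $C_1\boxtimes\cdots\boxtimes C_m$ has derived induction concentrated in degree $e$, so $C_1\circ\cdots\circ C_m\simeq\Kos(x_1,\cdots,x_m;U)[-e]$. By the claim, the $x_i$ and the $y_i$ are two minimal generating sets of the maximal ideal of $\End(U)$, so they have isomorphic Koszul complexes. We get
\[ C_1\circ\cdots\circ C_m\simeq\Kos(y_1,\cdots,y_m;U)[-e].\]
The remaining steps apply verbatim to the products of the $T$'s and of the $C$'s, and we write them for the latter.

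{\bf Step 2: the braid.} For each $c$, replace the two occurrences of $c$ in $\Gamma$ by $2c$ and $2c+1$, in either order. This gives pairs $a_i'<b_i'$ which partition $\{0,\cdots,2m-1\}$. Choose a reduced word for the permutation $2i-2\mapsto a_i'$, $2i-1\mapsto b_i'$. In the corresponding wiring diagram, the two strands leaving the $i$-th cup never cross each other, and at every crossing the strand from the earlier cup moves to the right. Let $\beta$ be the braid in which this strand always passes over. Applying Proposition~\ref{prop:crossing} once for each crossing, we get
\[ C(a_1',b_1')\circ\cdots\circ C(a_m',b_m')\simeq\Theta_{\beta}(C_1\circ\cdots\circ C_m),\]
where only the complexes $\Theta_r^+$ appear in $\Theta_{\beta}$.

{\bf Step 3: caps.} We apply $E_0E_2\cdots E_{2m-2}$ to both sides. On the left, the residues $2c$ and $2c+1$ lie in different factors, so we obtain the product of the $C(2a_i,2b_i)$. On the right we add caps joining $2c$ to $2c+1$. This produces a link diagram $D$, which we mark at the $m$ cups. If $D$ has $n_+$ positive and $n_-$ negative crossings, then our cube of resolutions lies in degrees $-n_+-n_-,\cdots,0$, while $\CKh(D)$ lies in degrees $-n_-,\cdots,n_+$. Theorem~\ref{thm:known} therefore gives
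\begin{equation}\label{eq:spread}
C(2a_1,2b_1)\circ\cdots\circ C(2a_m,2b_m)\simeq L_0'\oo\Kos(y_1,\cdots,y_m;\CKh(D))[n_+-e].
\end{equation}
For $c=1,\cdots,m-1$ in turn, we now lower the two residues equal to $2c$ until they reach $c$, using the functors $E_r^2$. By Lemma~\ref{lem:double}, each step replaces the product on the left by two copies of the next product, and the simple module on the right by two copies of the next simple module. The multiplicities are thus unchanged, and \eqref{eq:spread} remains true with $a_i,b_i,L_0$ in place of $2a_i,2b_i,L_0'$.

{\bf Step 4: the link and the shift.} Use right-handed coordinates $(\xi,\eta,\zeta)$, so that $D$ is drawn in the $(\xi,\zeta)$-plane and $\eta$ increases away from the viewer. Since earlier strands pass over later ones, we may place the $i$-th cup together with its two strands in the plane $\eta=i$, where they form an embedded arc. The caps lie above all these arcs. We straighten each arc within its plane, and move the endpoints $2c,2c+1$ to the same abscissa. Seen from above, the arcs become the horizontal segments of $\Gamma$, and the caps become the vertical segments passing over them. So $D$ represents $K$.

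A crossing of $D$ is positive exactly when its two strands are oriented in the same vertical direction. The upward strands end at the $v_i$ and the downward ones at the $u_i$, hence
\[ n_+=\#\{i<j:v_i>v_j\}+\#\{i<j:u_i>u_j\}.\]
Since the $u_i$ are distinct, and so are the $v_i$, we get
\[ e-n_+=\binom{m}{2}+\#\{i<j:v_i<v_j\}+\#\{i<j:u_i<u_j\}=s_0.\qedhere\]
\end{proof}

For a knot, the pointed complex is determined by reduced homology. The first half of the following argument is from \cite{BLS}*{Section~2}.

\begin{lemma}\label{lem:pointed}
If $D$ represents a knot $K$, then the cohomology of $\Kos(y_1,\cdots,y_m;\CKh(D))$ has Poincar\'e polynomial $(1+t)^m\cdot P_K(t)$.
\end{lemma}

\begin{proof}
If $y',y''$ come from two points of a strand on opposite sides of a crossing, then $y'+y''=dh+hd$, where $h$ is given up to signs by the reverse saddle at that crossing. The map $h$ commutes with all the marked point operators, and homotopic maps have isomorphic cones. Since $K$ is connected, we can replace $y_2,\cdots,y_m$ one at a time by $\pm y_1$. After a change of basis we get $\Kos(y_1,0,\cdots,0;\CKh(D))$, so it suffices to treat the case $m=1$.

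Using the Frobenius extension $\kk[y^2]\subset\kk[y]$ in place of $\kk\subset A$ \cites{lee,kho-frob}, we obtain a complex $\widehat{C}$ of free $\kk[y_1]$-modules such that $\widehat{C}/y_1^2\widehat{C}=\CKh(D)$, and such that $\widehat{C}/y_1\widehat{C}$ is the reduced complex. Therefore
\[ \Kos(y_1;\CKh(D))=\widehat{C}\oo_{\kk[y_1]}\left[A\overset{y}{\lra}A\right].\]
Since $\kk[y_1]$ has global dimension one, the second factor is isomorphic to $\kk\oplus\kk[-1]$ in its derived category, and the conclusion follows.
\end{proof}

\section{From vector bundles to line bundles}\label{sec:line-bundles}

In this section we realize the complexes $C(a,b)$ by line bundles on $\Fl_4$, and deduce Theorem~\ref{thm:main}. We begin with a non-vanishing statement on $\Fl_3$. It is contained in \cite{griffith}, and it has a short proof using the description of weight spaces in \cite{KMRR}.

\begin{lemma}\label{lem:SL3}
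If $0\leq a<b<p$ then $\bH(b+2p,a+p,b+2p)\neq 0$.
\end{lemma}

\begin{proof}
Let $\delta=b-a$ and $d=p+\delta-1$. By \cite{KMRR}*{Section~2}, the group $H^2(b+2p,a+p,b+2p)$ is a determinant twist of $H^1(\mathbf{P}^2,D^d\mc{R}(d-1))$, where $\mc{R}=\Omega(1)$. Moreover, the weight space $(d-1,p-1,\delta)$ of the latter group is the degree $d$ part of
\[ \kk[z_1,z_2,z_3]/(z_1^d,z_2^p,z_3^{\delta+1},z_1+z_2+z_3)\simeq\kk[z_2,z_3]/(z_2^p,z_3^{\delta+1},(z_2+z_3)^d).\]
This is spanned by $z_2^{p-1}z_3^{\delta}$, and it is non-zero because $\binom{p+\delta-1}{\delta}$ is divisible by $p$.
\end{proof}

\begin{proposition}\label{prop:quadruple}
If $0\leq a<b<p$ then
\[
\begin{aligned}
\tau_{a+2p}\,\tau_{b+2p}\,\bH(b+2p,a+p,a,b+2p)&\simeq C(a,b)[-2],\\
\sigma_{b-p}\,\sigma_{a-p}\,\bH(a-p,b+p,b,a-p)&\simeq C(a,b)[-2].
\end{aligned}
\]
\end{proposition}

\begin{proof}
The second isomorphism is obtained by applying $\iota$ to the first one for the pair $(p-1-b,p-1-a)$. To prove the first, we write $w=b+2p$, $w'=a+2p$, $S=S(a)$, $T=T(a,b)$, and
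\[ X=\ch{w}\circ S\circ\ch{w},\quad\tau=\tau_{w'}\tau_w,\quad F=F_{b-1}\cdots F_a,\quad E=E_a\cdots E_{b-1}.\]

{\bf Step 1: $\tau X$ is the cone of an endomorphism of $T$.} By linkage, $L(w',a+p,a)$ is the only possible composition factor of $S\circ\ch{w'}$ and of $\ch{w'}\circ S$. Corollary~\ref{cor:top-factor} then gives
\begin{equation}\label{eq:swap}
S\circ\ch{w'}\simeq\ch{w'}\circ S[-2].
\end{equation}
We apply \eqref{eq:leibniz} to $F_a$, and note that each of $F_{a+1},\cdots,F_{b-1}$ subsequently acts on a single factor of the outer terms. This gives exact triangles
\[ S\circ\ch{w}\to F(S\circ\ch{w'})\to T\circ\ch{w'}\overset{+1}{\to},\qquad \ch{w'}\circ T\to F(\ch{w'}\circ S)\to\ch{w}\circ S\overset{+1}{\to}.\]
We multiply both triangles on the left by $\ch{w}$. The last term of the second one becomes zero by \eqref{eq:bott}. Using \eqref{eq:swap}, the first one turns into
\[ X\lra\ch{w}\circ\ch{w'}\circ T[-2]\lra\ch{w}\circ T\circ\ch{w'}\overset{+1}{\lra}.\]
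The entries of $T$ are at most $b+p<w'$, so by Lemma~\ref{lem:removal} the functor $\tau$ sends each of the last two terms to $T[-2]$. It follows that
\[ \tau X\simeq\left[T\overset{\phi}{\lra}T\right][-2]\quad\text{ for some }\phi\in\End(T)=\kk[x]/(x^2).\]
It remains to show that $\phi$ is neither invertible nor zero.

{\bf Step 2: $\phi$ is not invertible.} By linkage, the only possible composition factors of $X$ are
\[ \widetilde{L}_+=L(w,w',b+p,a)\quad\text{ and }\quad\widetilde{L}_-=L(w,w',a+p,b),\]
and we have $\tau\widetilde{L}_{\pm}=L_{\pm}$ by \eqref{eq:smith}. If $\phi$ were invertible we would get $X=0$. However $\sigma_aX\simeq\bH(w,a+p,w)[-1]$ by \eqref{eq:sigma}, and this is non-zero by Lemma~\ref{lem:SL3}.

{\bf Step 3: $\phi$ is not zero.} If $\phi=0$ then $L_-$ occurs four times in $\tau X$, so $\widetilde{L}_-$ occurs four times in $X$. The weight of $\widetilde{L}_-$ is smaller than that of $\widetilde{L}_+$, so linkage gives $\widetilde{L}_-=\bH(w,w',a+p,b)$. By \eqref{eq:leibniz} and \eqref{eq:bott} we get $E\widetilde{L}_-=\nabla(w,w',a+p,a)\neq 0$. Since $E$ is exact, the total cohomology of $EX$ has length at least four. On the other hand, \eqref{eq:leibniz} gives an exact triangle
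\[ \bH(w',a+p,a,w)\lra EX\lra\bH(w,a+p,a,w')\overset{+1}{\lra}.\]
By linkage, $L(w,w',a+p,a)$ is the only possible composition factor of the outer terms, and by Corollary~\ref{cor:top-factor} it occurs once in each. So the total cohomology of $EX$ has length at most two, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each $c\in\{0,\cdots,m-1\}$ is an endpoint of one horizontal segment of each sign. Hence $\ul{l}(\Gamma)$ has four entries of each of these residues, all in the interval $[-p,3p)$. The only strictly decreasing sequence with these properties is the sequence $\ul{\mu}$ that lists the integers $c+jp$ for $0\leq c<m$ and $-1\leq j\leq 2$. By linkage, $L=L(\ul{\mu})=\nabla(\ul{\mu})$ and
\[ \bH(\ul{l}(\Gamma))\simeq\bigoplus_i L^{\oplus d_i}[-i]\quad\text{ for some }d_i\geq 0.\]
The restriction of $L$ to $\SL_{4m}$ has the stated highest weight. The exact functor
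\[ \Phi=\sigma_{-p+m-1}\cdots\sigma_{-p+1}\,\sigma_{-p}\ \tau_{2p}\,\tau_{2p+1}\cdots\tau_{2p+m-1}\]
sends $L$ to $L_0$, so $d_i$ is the multiplicity of $L_0$ in the $i$-th cohomology of $\Phi\bH(\ul{l}(\Gamma))$.

We write $\bH(\ul{l}(\Gamma))=X_1\circ\cdots\circ X_m$, with one factor for each quadruple, and we apply the functors $\tau_{2p+c}$ for $c=m-1,\cdots,0$. When we reach $\tau_{2p+c}$, all factors have entries at most $2p+c$. The only factor that can have $2p+c$ as an entry comes from the segment of sign $+$ ending at $c$. Indeed, the other factors of sign $+$ do not involve the residue $c$, and those of sign $-$ have entries less than $2p$. By Lemma~\ref{lem:removal}, $\tau_{2p+c}$ acts on this one factor, up to a shift that depends only on the ranks of the preceding factors. In the same way, \eqref{eq:sigma} shows that $\sigma_{-p+c}$ acts on the factor coming from the segment of sign $-$ ending at $c$. Proposition~\ref{prop:quadruple} now yields
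\[ \Phi\bH(\ul{l}(\Gamma))\simeq C(a_1,b_1)\circ\cdots\circ C(a_m,b_m)[-2m-g],\]
where $g$ is the sum of the shifts.

The same computation applies to $\ul{l}^{\sharp}(\Gamma)$, with the same $g$, and with the $i$-th quadruple contributing $\bH(v_i+p,u_i)[-2]$. We get
\[\Phi\bH(\ul{l}^{\sharp}(\Gamma))\simeq\bH(v_1+p,u_1,\cdots,v_m+p,u_m)[-2m-g].\]
As $\ul{l}^{\sharp}(\Gamma)$ is a permutation of $\ul{\mu}$, Corollary~\ref{cor:top-factor} shows that $s=s_0+2m+g$. Part (1) follows from Proposition~\ref{prop:grid} and Lemma~\ref{lem:pointed}.

For part (2), we have
\[ \bH(\ul{l}(\Gamma),\ul{f})=\bH(\ul{l}(\Gamma))\circ\bH(\ul{f})\simeq\bigoplus_i\bH(\ul{\mu},\ul{f})^{\oplus d_i}[-i].\]
The sequence $(\ul{\mu},\ul{f})$ is a permutation of $(3p-1,3p-2,\cdots,-p)$. By linkage and Corollary~\ref{cor:top-factor}, $\bH(\ul{\mu},\ul{f})$ is a power of the determinant, placed in degree $\inv(\ul{\mu},\ul{f})=s'-s$. This completes the proof.
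\end{proof}

\section{Weights of width less than $2p$}\label{sec:width-2p}

In this final section we prove Theorem~\ref{thm:width-2p}. We first identify the objects of $\mc{A}_{(1^{2m})}$, as is done in \cite{BS} for category $\mc{O}$. For a crossingless matching $z$ of $\{0,\cdots,2m-1\}$, we let $U_z\in\mc{A}$ be the corresponding module. We let $\ul{\mu}_z$ be the decreasing sequence whose entries are $r+p$ for the left endpoints $r$ of the arcs of $z$, and $r$ for the right endpoints.

\begin{lemma}\label{lem:projective}
The module $U_z$ is the projective cover of $L(\ul{\mu}_z)$ in $\mc{C}$.
\end{lemma}

\begin{proof}
The module $L_0$ is projective in $\mc{C}$, and the functors $E_r,F_r$ are exact and biadjoint, so $U_z$ is projective. It is indecomposable since $\End(U_z)$ is local. We build $z$ from an empty diagram by creating cups and moving endpoints, and compute characters using \eqref{eq:leibniz} and \eqref{eq:bott}. Creating a cup gives two terms, with labels $\uparrow\downarrow$ and $\downarrow\uparrow$ at its endpoints, while moving an endpoint preserves its label. So the Weyl modules occurring in $U_z$ are those that put opposite labels at the two ends of each arc. Among their weights, $\ul{\mu}_z$ is the smallest in the dominance order. The conclusion follows because the projective cover of $L(\ul{\mu})$ in the highest weight category $\mc{C}$ is filtered by $\Delta(\ul{\mu})$ and Weyl modules of larger weight.
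\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width-2p}]
Let $\beta$ be the braid in $D(\ul{l},\ul{\mu})$. The labels of $\ul{\mu}$ that are not joined by caps form a word $\downarrow^j\uparrow^k$. We set $2m=n+j+k$, so that $2m\leq 2n\leq p$.

{\bf Step 1: separating the residues.} We number the positions in $\beta$ by $j,\cdots,j+n-1$. Let $\ul{l}'$ have the same labels as $\ul{l}$, with the residue of $l_i'$ equal to the top position of strand $i$. Let $\ul{\mu}'$ be the decreasing sequence with residues $j,\cdots,j+n-1$ whose labels are those written at the top of $\beta$. Then $\ul{l}$ lies in the closure of the alcove of $\ul{l}'$, and the element of the affine Weyl group that takes $\ul{l}'$ to $\ul{\mu}'$ also takes $\ul{l}$ to $\ul{\mu}$. Since we placed $\uparrow$ before $\downarrow$ in case of a tie, $\ul{\mu}$ lies in the upper closure of the alcove of $\ul{\mu}'$. The translation principle \cite{jantzen}*{II.7.11, II.7.15} gives
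\[ [H^i(\ul{l}):L(\ul{\mu})]=[H^i(\ul{l}'):L(\ul{\mu}')].\]

{\bf Step 2: closing up the endpoints at the top.} Let
\[ \ul{\gamma}=(p+j-1,\cdots,p,\ 2m-1,\cdots,j+n)\in\bb{Z}^{j+k},\]
so that $Y=\nabla(\ul{\gamma})$ is simple. Let $\mc{C}'$ be the category of $\GL_n$-modules whose composition factors have entries in $[0,2p)$, and the same content and sum as $\ul{l}'$. If $\ul{\alpha}$ is a weight of $\mc{C}'$, then every entry of $\ul{\gamma}$ is larger than the entries of $\ul{\alpha}$ labeled $\downarrow$, is smaller than those labeled $\uparrow$, and is within distance $p$ of all of them. We write $\widetilde{\ul{\alpha}}$ for the decreasing rearrangement of $(\ul{\alpha},\ul{\gamma})$, we let $d$ be $(j+k)$ times the number of labels $\downarrow$ in $\ul{l}$, and we define
\[ J(X)=X\circ Y[d].\]
By \eqref{eq:bott} we have $J\nabla(\ul{\alpha})=\nabla(\widetilde{\ul{\alpha}})$. Applying \eqref{eq:bott} to $Y\circ\nabla(\ul{\alpha})$ and using \eqref{eq:serre}, we also get $J\Delta(\ul{\alpha})=\Delta(\widetilde{\ul{\alpha}})$. Every object of $\mc{C}'$ has a finite left resolution in $\mc{C}'$ by modules with a Weyl filtration, and a finite right resolution by modules with a good filtration. Hence $J$ sends modules in $\mc{C}'$ to modules, and is exact. It follows that $JL(\ul{\alpha})$ is the image of a map $\Delta(\widetilde{\ul{\alpha}})\to\nabla(\widetilde{\ul{\alpha}})$, so it is $L(\widetilde{\ul{\alpha}})$ or zero. It cannot be zero, since no other composition factor of $\nabla(\ul{\alpha})$ can account for $L(\widetilde{\ul{\alpha}})$ in $\nabla(\widetilde{\ul{\alpha}})$.

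Adjoining $\ul{\gamma}$ adds $j$ labels $\uparrow$ on the left and $k$ labels $\downarrow$ on the right. Therefore $JL(\ul{\mu}')=L(\ul{\mu}_z)$, where the matching $z$ consists of the caps of $D(\ul{l},\ul{\mu})$, together with nested arcs joining the unmatched points to the new ones. By Lemma~\ref{lem:projective},
\begin{equation}\label{eq:mult-as-hom}
[H^i(\ul{l}):L(\ul{\mu})]=\dim\Hom\left(U_z,H^i(J\bH(\ul{l}'))\right).
\end{equation}

{\bf Step 3: the cube of resolutions.} Let $\ul{l}^0$ have the same labels as $\ul{l}$, with the residue of $l_i^0$ equal to the bottom position of strand $i$. We have $\inv(\ul{l}^0)=\nu$, and $(\ul{l}^0,\ul{\gamma})$ is a permutation of
\[ \ul{\mu}_{z_0}=(p+m-1,\cdots,p,\ 2m-1,\cdots,m),\]
where $z_0$ is the matching by $m$ nested arcs. This sequence has width less than $p$, so by Bott's theorem $J\bH(\ul{l}^0)\simeq L(\ul{\mu}_{z_0})[-\nu]$. We now view $\beta$ as a braid on $2m$ strands, by adding $j$ vertical strands on the left and $k$ on the right. Applying Proposition~\ref{prop:crossing} to $\ch{l_1^0}\circ\cdots\circ\ch{l_n^0}\circ Y$, once for each crossing, we get
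\[ J\bH(\ul{l}')\simeq\Theta_{\beta}L(\ul{\mu}_{z_0})[-\nu].\]
Since $U_z$ is projective in $\mc{C}$, the number \eqref{eq:mult-as-hom} is the dimension of $H^{i-\nu}$ of the complex
\begin{equation}\label{eq:final-complex}
\Hom\left(U_z,\Theta_{\beta}L(\ul{\mu}_{z_0})\right)\simeq\mc{S}\left(\Theta_{\beta^{-1}}U_z\right),\quad\text{ where }\mc{S}=\Hom\left(-,L(\ul{\mu}_{z_0})\right).
\end{equation}

Let $\widetilde{D}$ be the tangle obtained by placing the caps of $z$ on top of $\beta$. By Theorem~\ref{thm:known}, $\Theta_{\beta^{-1}}U_z$ is Bar-Natan's complex for the reflection of $\widetilde{D}$ in a horizontal line. Reflecting back and turning cobordisms upside down, we may view $\mc{S}$ as a covariant functor. Then \eqref{eq:final-complex} is its value on the cube of resolutions of $\widetilde{D}$, with the horizontal resolution in degree $0$.

By Lemma~\ref{lem:projective}, $\mc{S}$ sends $z_0$ to $\kk$ and every other matching to zero. Dots on the arcs of $z_0$ are nilpotent, so they act by zero. Consequently, $\mc{S}$ sends a resolution with $c$ circles to $A^{\oo c}$ if its arcs form $z_0$, and to zero otherwise. Merging a circle into an arc is $1\mapsto 1$, $y\mapsto 0$, and the neck-cutting relation shows that splitting a circle off an arc is $1\mapsto y$. Finally, $\widetilde{D}$ is obtained from $D(\ul{l},\ul{\mu})$ by bending its top endpoints down, those labeled $\downarrow$ to the left and those labeled $\uparrow$ to the right. The endpoints of $\widetilde{D}$ are then labeled $\uparrow^m\downarrow^m$, so a resolution is admissible exactly when its arcs form $z_0$. Hence \eqref{eq:final-complex} is $\CKh(\ul{l},\ul{\mu})$, as desired.
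\end{proof}

\begin{bibdiv}
\begin{biblist}

\bib{andersen-h1}{article}{author={Andersen, Henning Haahr}, title={The first cohomology group of a line bundle on $G/B$}, journal={Invent. Math.}, volume={51}, date={1979}, pages={287--296}}

\bib{andersen-linkage}{article}{author={Andersen, Henning Haahr}, title={The strong linkage principle}, journal={J. Reine Angew. Math.}, volume={315}, date={1980}, pages={53--59}}

\bib{andersen-survey}{article}{author={Andersen, Henning Haahr}, title={Representation theory via cohomology of line bundles}, journal={Transform. Groups}, volume={28}, date={2023}, pages={1033--1058}}

\bib{BLS}{article}{author={Baldwin, John A.}, author={Levine, Adam Simon}, author={Sarkar, Sucharit}, title={Khovanov homology and knot Floer homology for pointed links}, journal={J. Knot Theory Ramifications}, volume={26}, date={2017}, pages={1740004}}

\bib{bar-natan}{article}{author={Bar-Natan, Dror}, title={Khovanov's homology for tangles and cobordisms}, journal={Geom. Topol.}, volume={9}, date={2005}, pages={1443--1499}}

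\bib{BHPW}{article}{author={Beliakova, Anna}, author={Hogancamp, Matthew}, author={Putyra, Krzysztof K.}, author={Wehrli, Stephan M.}, title={On the functoriality of $\mathfrak{sl}_2$ tangle homology}, journal={Algebr. Geom. Topol.}, volume={23}, date={2023}, pages={1303--1361}}

\bib{BFK}{article}{author={Bernstein, Joseph}, author={Frenkel, Igor}, author={Khovanov, Mikhail}, title={A categorification of the Temperley--Lieb algebra and Schur quotients of $U(\mathfrak{sl}_2)$ via projective and Zuckerman functors}, journal={Selecta Math. (N.S.)}, volume={5}, date={1999}, pages={199--241}}

\bib{BD}{article}{author={Brundan, Jonathan}, author={Davidson, Nicholas}, title={Categorical actions and crystals}, journal={Contemp. Math.}, volume={683}, date={2017}, pages={105--147}}

\bib{BSW}{article}{author={Brundan, Jonathan}, author={Savage, Alistair}, author={Webster, Ben}, title={Heisenberg and Kac--Moody categorification}, journal={Selecta Math. (N.S.)}, volume={26}, date={2020}, pages={Paper No. 74}}

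\bib{BS}{article}{author={Brundan, Jonathan}, author={Stroppel, Catharina}, title={Highest weight categories arising from Khovanov's diagram algebra III: category $\mathcal{O}$}, journal={Represent. Theory}, volume={15}, date={2011}, pages={170--243}}

\bib{CK}{article}{author={Cautis, Sabin}, author={Kamnitzer, Joel}, title={Knot homology via derived categories of coherent sheaves. I. The $\mathfrak{sl}(2)$-case}, journal={Duke Math. J.}, volume={142}, date={2008}, pages={511--588}}

\bib{CR}{article}{author={Chuang, Joseph}, author={Rouquier, Rapha\"el}, title={Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, journal={Ann. of Math. (2)}, volume={167}, date={2008}, pages={245--298}}

\bib{cromwell}{article}{author={Cromwell, Peter R.}, title={Embedding knots and links in an open book. I. Basic properties}, journal={Topology Appl.}, volume={64}, date={1995}, pages={37--58}}

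\bib{donkin}{article}{author={Donkin, Stephen}, title={The cohomology of line bundles on the three-dimensional flag variety}, journal={J. Algebra}, volume={307}, date={2007}, pages={570--613}}

\bib{GL}{article}{author={Galashin, Pavel}, author={Lam, Thomas}, title={Positroids, knots, and $q,t$-Catalan numbers}, journal={Duke Math. J.}, volume={173}, date={2024}, pages={2117--2195}}

\bib{gao-raicu}{article}{author={Gao, Zhao}, author={Raicu, Claudiu}, title={Cohomology of line bundles on the incidence correspondence}, journal={Trans. Amer. Math. Soc. Ser. B}, volume={11}, date={2024}, pages={64--97}}

\bib{griffith}{article}{author={Griffith, Walter Lawrence, Jr.}, title={Cohomology of flag varieties in characteristic $p$}, journal={Illinois J. Math.}, volume={24}, date={1980}, pages={452--461}}

\bib{GN}{article}{author={Grigsby, J. Elisenda}, author={Ni, Yi}, title={Sutured Khovanov homology distinguishes braids from other tangles}, journal={Math. Res. Lett.}, volume={21}, date={2014}, pages={1263--1275}}

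\bib{GW}{article}{author={Grigsby, J. Elisenda}, author={Wehrli, Stephan M.}, title={On the colored Jones polynomial, sutured Floer homology, and knot Floer homology}, journal={Adv. Math.}, volume={223}, date={2010}, pages={2114--2165}}

\bib{jantzen}{book}{author={Jantzen, Jens Carsten}, title={Representations of algebraic groups}, series={Mathematical Surveys and Monographs}, volume={107}, edition={2}, publisher={American Mathematical Society}, date={2003}}

\bib{kho}{article}{author={Khovanov, Mikhail}, title={A categorification of the Jones polynomial}, journal={Duke Math. J.}, volume={101}, date={2000}, pages={359--426}}

\bib{kho-frob}{article}{author={Khovanov, Mikhail}, title={Link homology and Frobenius extensions}, journal={Fund. Math.}, volume={190}, date={2006}, pages={179--190}}

\bib{KM}{article}{author={Kronheimer, Peter B.}, author={Mrowka, Tomasz S.}, title={Khovanov homology is an unknot-detector}, journal={Publ. Math. Inst. Hautes \'Etudes Sci.}, volume={113}, date={2011}, pages={97--208}}

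\bib{KMRR}{article}{author={Kyomuhangi, Annet}, author={Marangone, Emanuela}, author={Raicu, Claudiu}, author={Reed, Ethan}, title={Cohomology on the incidence correspondence and related questions}, journal={arXiv:2411.13450}, date={2024}}

\bib{KMRR2}{article}{author={Kyomuhangi, Annet}, author={Marangone, Emanuela}, author={Raicu, Claudiu}, author={Reed, Ethan}, title={Cohomology characters on the incidence correspondence}, journal={arXiv:2609.01371}, date={2026}}

\bib{LQR}{article}{author={Lauda, Aaron D.}, author={Queffelec, Hoel}, author={Rose, David E. V.}, title={Khovanov homology is a skew Howe $2$-representation of categorified quantum $\mathfrak{sl}_m$}, journal={Algebr. Geom. Topol.}, volume={15}, date={2015}, pages={2517--2608}}

\bib{lee}{article}{author={Lee, Eun Soo}, title={An endomorphism of the Khovanov invariant}, journal={Adv. Math.}, volume={197}, date={2005}, pages={554--586}}

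\bib{liu}{article}{author={Liu, Linyuan}, title={Cohomologie des fibr\'es en droites sur $\mathrm{SL}_3/B$ en caract\'eristique positive: deux filtrations et cons\'equences}, journal={J. Eur. Math. Soc.}, volume={26}, date={2024}, pages={1365--1422}}

\bib{MO}{article}{author={Manolescu, Ciprian}, author={Ozsv\'ath, Peter}, title={On the Khovanov and knot Floer homologies of quasi-alternating links}, journal={Proceedings of the G\"okova Geometry-Topology Conference 2007}, date={2008}, pages={60--81}}

\bib{rai-vdb}{article}{author={Raicu, Claudiu}, author={VandeBogert, Keller}, title={Stable sheaf cohomology on flag varieties}, journal={J. Amer. Math. Soc.}, volume={39}, date={2026}, pages={985--1026}}

\bib{rouquier}{article}{author={Rouquier, Rapha\"el}, title={$2$-Kac--Moody algebras}, journal={arXiv:0812.5023}, date={2008}}

\bib{stroppel}{article}{author={Stroppel, Catharina}, title={Parabolic category $\mathcal{O}$, perverse sheaves on Grassmannians, Springer fibres and Khovanov homology}, journal={Compos. Math.}, volume={145}, date={2009}, pages={954--992}}

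\end{biblist}
\end{bibdiv}
\end{document}
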